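\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ee}{\mathbf{e}}
\newcommand{\uu}{\mathbf{u}}
\newcommand{\vv}{\mathbf{v}}
\newcommand{\ww}{\mathbf{w}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\rr}{\mathbf{r}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\CSP}{CSP}
\DeclareMathOperator{\STAB}{STAB}

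\title[Hyperbolic integrality gaps]{Hyperbolic polynomials and \\ the limits of convex relaxation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Semidefinite programs of polynomial size are known to give poor approximations to many combinatorial problems. These results do not cover hyperbolic programs, since some hyperbolicity cones have no semidefinite lift. We prove that hyperbolic programs fail as well. Any relaxation of Max 2-CSP, or of the stable set polytope of an explicit graph, that is accurate up to a constant factor needs a hyperbolic polynomial of degree $N^{\Omega(\log N/\log\log N)}$. No restriction is placed on the number of variables or on the coefficients. Polynomial degree does not even achieve the factor $2^{\sqrt{\log N}/\log\log N}/3$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main result}

Unconditional limits on approximation by general semidefinite programs begin with the next theorem.

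\begin{theorem}[Lee, Raghavendra and Steurer \cite{LRS}]\label{LRSthm}
For each $s>7/8$ there is $c>0$ such that every semidefinite relaxation of Max-3SAT on $n$ variables of size at most $n^{c\log n/\log\log n}$ gives the value $1$ to some instance whose optimum is at most $s$.
\end{theorem}

Constant factors were ruled out for the stable set problem in \cite{BFPS}, and the bounds on the size have recently become exponential \cite{KL,BI}.

Hyperbolicity cones form a wider class than the sections of positive semidefinite cones, and a good deal of matrix theory survives in them. Br\"and\'en \cite{Bra} showed that this is so for the solution of the Kadison--Singer problem by Marcus, Spielman and Srivastava \cite{MSS}. The opposite question is whether the wider class can do something that matrices cannot. In particular, Raghavendra, Ryder, Srivastava and Weitz \cite{RRSW} asked whether hyperbolicity cones lead to better algorithms for combinatorial optimization, and Saunderson \cite{Sau} asked for lower bounds on hyperbolic lifts; see also \cite{FGPST}. We now know that some hyperbolicity cones are not projections of spectrahedra of any size \cite{OAI}, so such bounds cannot be had by passing to matrices. The arguments of \cite{LRS,KL} do not carry over either. They write a positive semidefinite matrix as $A^*A$ and analyze the factor $A$, and a vector in a hyperbolicity cone has no such factor. The obstruction found in \cite{Sau} concerns exact lifts of non-polyhedral cones.

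Our aim is to prove a counterpart of Theorem~\ref{LRSthm} for all hyperbolicity cones (Theorem~\ref{main}). To our knowledge it is the first superpolynomial lower bound for constant-factor approximation by hyperbolic programs. It is weaker than the semidefinite results in two respects: the bound is quasi-polynomial, and the alphabet grows with the number of variables. Like \cite{Bra}, the proof finds a good choice of signs using only the eigenvalues of a hyperbolic polynomial, but it does not use the partition theorem of that paper.

After the background and the statements below, we proceed as follows. Section~\ref{ssigns} contains the signing theorem which replaces the factorization $A^*A$. In Section~\ref{slow} we show that a lift, after averaging, is close to a sum of functions of few variables. In Section~\ref{smeasures} we construct signed measures to which the signing theorem applies. Section~\ref{sprivate} turns them into instances of Max 2-CSP by means of a zero-knowledge proof system. The pieces are assembled in Section~\ref{sproof}, and Section~\ref{sspec} treats stable sets and norms. \\[1ex]

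Let $V$ be a finite-dimensional real vector space. A homogeneous polynomial $h$ on $V$ is \emph{hyperbolic} with respect to $\ee$ if $h(\ee)>0$ and, for every $\vv\in V$,
$$
h(t\ee-\vv)=h(\ee)\prod_i\big(t-\lambda_i(\vv)\big)
$$
with real numbers $\lambda_i(\vv)$, the \emph{eigenvalues} of $\vv$. The \emph{hyperbolicity cone} $\Lambda_+$ consists of the vectors with nonnegative eigenvalues, and its interior $\Lambda_{++}$ consists of those with positive eigenvalues. We write $\uu\preceq\vv$ if $\vv-\uu\in\Lambda_+$. Put
$$
\tr_\ee(\vv)=\sum_i\lambda_i(\vv)=\frac{D_\vv h(\ee)}{h(\ee)},\qquad \|\vv\|_\ee=\max_i|\lambda_i(\vv)|.
$$
Constant polynomials are allowed. For them $\Lambda_+=V$, and both quantities are zero.

\begin{theorem}[G\aa rding \cite{Ga}; see also \cite{Ren,Bra}]\label{garding}
The cone $\Lambda_+$ is convex. If $\ww\in\Lambda_{++}$, then $h$ is hyperbolic with respect to $\ww$, with the same cone. The function $\|\cdot\|_\ww$ is a seminorm, and $\|\vv\|_\ww\le\eta$ if and only if $-\eta\ww\preceq\vv\preceq\eta\ww$.
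\end{theorem}

A set $Q$ has a \emph{hyperbolic lift of degree $d$} if
$$
Q=\pi(\Lambda_+\cap L),
$$
where $\Lambda_+\subseteq V$ is the cone of a hyperbolic polynomial of degree at most $d$, $L$ is an affine subspace and $\pi$ is an affine map. The dimension of $V$ is arbitrary. Linear programs with $d$ inequalities and semidefinite programs with $d\times d$ matrices are special cases, and degrees add under products of cones.

Max 2-CSP has $N$ variables with values in $[N]=\{1,\ldots,N\}$. An \emph{instance} is a probability distribution on constraints $(y_i,y_j)\in\Phi$, where $i<j$ and $\Phi\subseteq[N]^2$. Let $\cI_N$ be the set of all $(i,j,\alpha,\beta)\in[N]^4$ with $i<j$. For $y\in[N]^N$, let $\chi(y)\in\{0,1\}^{\cI_N}$ indicate the quadruples with $y_i=\alpha$ and $y_j=\beta$, and let
$$
\CSP_N=\conv\{\chi(y):y\in[N]^N\}.
$$
We identify an instance with the linear form
$$
f(\chi)=\EE\sum_{(\alpha,\beta)\in\Phi}\chi_{ij\alpha\beta}.
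$$
Thus $f(\chi(y))$ is the probability that $y$ satisfies a random constraint, and the optimum is $\val(f)=\max_{\CSP_N}f$. Throughout, $\log$ has base $2$.

\begin{theorem}\label{main}
There are absolute constants $c>0$ and $N_0$ with the following property. Let $N\ge N_0$ and $2^{-\sqrt{\log N}/\log\log N}\le\epsilon\le1/2$, and put
$$
d(N,\epsilon)=N^{\frac{c\log N}{\log^2(1/\epsilon)\,\log\log N}}.
$$
If $Q\supseteq\CSP_N$ has a hyperbolic lift of degree at most $d(N,\epsilon)$, then there is an instance $f$ with
$$
\val(f)\le\epsilon\qquad\text{and}\qquad\sup_Qf\ge1-\epsilon.
$$
\end{theorem}

In the whole range of $\epsilon$ we have $d(N,\epsilon)\ge N^{c\log\log N}$, so the bound is always superpolynomial.

Let $G_N$ be the graph on $\cI_N$ in which two quadruples are adjacent when they give different values to a common variable, as in \cite{FGLSS}. It has fewer than $N^4$ vertices. Let $\STAB(G_N)$ be its stable set polytope, and let $U_N$ be the symmetric convex body of all vectors whose coordinatewise absolute value lies in $\STAB(G_N)$.

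\begin{theorem}\label{specifics}
Let $N\ge N_0$ and $3\le3C\le2^{\sqrt{\log N}/\log\log N}$, and put $D=d(N,1/(3C))$.
\begin{enumerate}
\item No set $Q$ with $\STAB(G_N)\subseteq Q\subseteq C\cdot\STAB(G_N)$ has a hyperbolic lift of degree at most $D$.
\item If $h$ is hyperbolic of degree at most $D/2$, then no linear image $Q$ of $\{\vv:\|\vv\|_\ee\le1\}$ satisfies $U_N\subseteq Q\subseteq C\cdot U_N$.
\end{enumerate}
\end{theorem}

\section{Signs with bounded independence}\label{ssigns}

We shall show that a polynomial family of vectors which is nearly in $\Lambda_+$ for pseudorandom signs is nearly in $\Lambda_+$ for most signs. This is the trace method, which is available in every hyperbolicity cone. Bounded independence is also the tool behind the semidefinite bounds of \cite{BI}.

\begin{lemma}\label{power}
For each $j\ge1$, the power sum $\vv\mapsto\sum_i\lambda_i(\vv)^j$ is a homogeneous polynomial of degree $j$.
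\end{lemma}

\begin{proof}
The $j$th elementary symmetric function of the eigenvalues is, up to sign, a coefficient of $t\mapsto h(t\ee-\vv)/h(\ee)$. It is therefore a homogeneous polynomial of degree $j$ in $\vv$. Apply Newton's identities.
\end{proof}

\begin{theorem}\label{signing}
Let $h$ be hyperbolic with respect to $\ee$, of degree at most $d$, where $d\ge1$. Let $\uu:\{\pm1\}^n\to V$ be a polynomial map of degree at most $K$. Suppose $\sigma\in\{\pm1\}^n$ is a random vector with $p$-wise independent uniform coordinates such that, always,
$$
-\eta\ee\preceq\uu(\sigma)\preceq B\ee,
$$
where $\eta\ge0$. Let $0<\delta\le B$ and $\ell=\lceil(B/\delta)\ln(8d)\rceil$. If $2\ell K\le p$ and $4\ell\eta\le B$, then for uniform $\theta\in\{\pm1\}^n$,
$$
\PP[\uu(\theta)+\delta\ee\in\Lambda_+]\ge3/4.
$$
\end{theorem}

\begin{proof}
Put
$$
\Psi(\theta)=\sum_i\lambda_i\big(\ee-\uu(\theta)/B\big)^{2\ell}\ge0.
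$$
By Lemma~\ref{power} this is a polynomial of degree at most $2\ell K\le p$, so $\EE\Psi(\theta)=\EE\Psi(\sigma)$. The eigenvalues of $\ee-\uu(\sigma)/B$ lie in $[0,1+\eta/B]$, which gives $\Psi(\sigma)\le d\exp(2\ell\eta/B)\le2d$. By Markov's inequality, $\Psi(\theta)\le8d$ with probability at least $3/4$. For such $\theta$ every eigenvalue of $\ee-\uu(\theta)/B$ is at most
$$
(8d)^{1/(2\ell)}\le\exp\big(\delta/(2B)\big)\le1+\delta/B.
$$
This says that $\uu(\theta)\succeq-\delta\ee$.
\end{proof}

\section{Averaging a lift}\label{slow}

A hyperbolicity cone need not have useful automorphisms, so a lift cannot be rescaled as in \cite{BDP}. We move the direction of hyperbolicity instead.

\begin{lemma}\label{center}
Let $h$ be hyperbolic of degree at most $d$, and let $\mathcal B\subset\Lambda_+$ be finite and nonempty. There is a face of $\Lambda_+$ containing $\mathcal B$ which is, in its span, the cone of a hyperbolic polynomial $\tilde h$ of degree at most $d$. Moreover, some $\ww\in\conv\mathcal B$ lies in the open cone of $\tilde h$ and satisfies $\tr_\ww(\bb)\le d$ for all $\bb\in\mathcal B$, where the trace is that of $\tilde h$.
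\end{lemma}

\begin{proof}
Take the smallest face containing the average $\vv$ of $\mathcal B$. It contains $\mathcal B$, and $\vv$ is in its relative interior. Louren\c co, Roshchina and Saunderson \cite[Section 3.1]{LoRS} proved that a face is the hyperbolicity cone, with respect to any point of its relative interior, of the restriction of some derivative $D_\ee^jh$ to its span. Call this restriction $\tilde h$.

Let $\ww$ maximize $\tilde h$ on $\conv\mathcal B$. Then $\tilde h(\ww)\ge\tilde h(\vv)>0$, so $\ww$ is in the open cone. For $\bb\in\mathcal B$, maximality and Euler's identity give
$$
D_\bb\tilde h(\ww)\le D_\ww\tilde h(\ww)\le d\,\tilde h(\ww).\qedhere
$$
\end{proof}

Next we hide $m$ variables among $m^5$, a device taken from \cite{CLRS,LRS}. A \emph{$k$-junta} is a function that depends on at most $k$ coordinates.

\begin{lemma}\label{hide}
Let $m\ge2$, $k\ge0$ and $\ww\in\Lambda_{++}$. Suppose $\bb:[m]^{[m]\times[m^4]}\to\Lambda_+$ satisfies $\tr_\ww(\bb(Y))\le d$ for all $Y$. For $\iota:[m]\to[m^4]$ and $y\in[m]^m$, define
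$$
\bb_\iota(y)=\EE\big[\bb(Y)\mid Y_{i,\iota(i)}=y_i\text{ for all }i\big],
$$
where $Y$ is uniform. For some $\iota$, the map $\bb_\iota$ is a sum of $k$-juntas and a remainder $\rr$ with $\|\rr(y)\|_\ww\le d\,m^{-k}$ for all $y$.
\end{lemma}

\begin{proof}
Take eigenvalues with respect to $\ww$. By Lemma~\ref{power}, $|\vv|^2=\sum_i\lambda_i(\vv)^2$ is a positive semidefinite quadratic form. We have $\|\vv\|_\ww\le|\vv|$ for all $\vv$, and $|\bb(Y)|\le\tr_\ww(\bb(Y))\le d$.

Let $\bb=\sum_T\bb_T$ be the Hoeffding decomposition. Here $\bb_T$ depends only on the coordinates in $T$ and has mean zero in each of them. With $\beta_T=(\EE|\bb_T|^2)^{1/2}$, orthogonality gives $\sum_T\beta_T^2\le d^2$. Since $Y_T$ takes $m^{|T|}$ values, $\max|\bb_T|\le m^{|T|/2}\beta_T$.

If $S$ is the graph of $\iota$, then $\bb_\iota=\sum_{T\subseteq S}\bb_T$. Let $\rr$ be the sum of the terms with $|T|>k$, and choose $\iota$ uniformly at random. A given $T$ lies in $S$ with probability at most $m^{-4|T|}$, and $S$ has at most $m^j$ subsets of size $j$. By the Cauchy--Schwarz inequality,
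$$
\EE\max_y|\rr(y)|\le\sum_{j>k}m^{j/2}\cdot m^{j/2}\big(m^{-4j}d^2\big)^{1/2}=d\sum_{j>k}m^{-j}\le d\,m^{-k}.\qedhere
$$
\end{proof}

\section{Signed measures on sequences of pointers}\label{smeasures}

To use Theorem~\ref{signing} we need $B$ to be much smaller than $p$. This is the main difficulty. We construct a set $X$ and signed measures $\mu_\theta$ on it which are all dominated by a small multiple of one probability measure. For pseudorandom $\theta$ they look locally like probability measures, while for most $\theta$ they make a false claim about $X$.

From now on $a$ is a large integer, and
\begin{equation}\label{param}
n=2^a,\qquad K=\left\lfloor\frac a{100\log a}\right\rfloor,\qquad B=a^{5K}\le n^{1/20},\qquad p=\lfloor\sqrt n\rfloor.
\end{equation}
Let $F$ be the field with $n$ elements, and let $\Omega=F\times\{\pm1\}$. A \emph{pointer} $(z,\zeta)\in\Omega$ \emph{agrees} with $\theta:F\to\{\pm1\}$ if $\zeta=\theta(z)$. Let $\rho_\theta$ be the uniform distribution on the pointers that agree with $\theta$. The \emph{agreement} of a sequence of pointers with $\theta$ is the fraction of its terms that agree with $\theta$.

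Fix a nontrivial additive character $\psi:F\to\{\pm1\}$, and let $\cS_r$ be the family of functions $\psi\circ P$, where $P\in F[z]$ has degree less than $r$. For uniform $P$, the values of $\psi\circ P$ are $r$-wise independent uniform signs.

\begin{theorem}\label{measures}
For all large $a$ there are $t\le n$, a set $X\subseteq\Omega^t$, a probability measure $\nu$ on $X$, and signed measures $\mu_\theta$ on $X$, for $\theta\in\{\pm1\}^F$, with the following properties.
\begin{enumerate}
\item Membership in $X$ is decided by a nondeterministic circuit of size $n^{O(1)}$.
\item For at least half of all $\theta$, every $x\in X$ has agreement at most $3/4$ with $\theta$.
\item For each $x\in X$, $\mu_\theta(x)$ is a polynomial in $\theta$ of degree at most $K$, and $|\mu_\theta(x)|\le B\nu(x)$.
\item If $J\subseteq[t]$ and $|J|\le K$, then the marginal of $\mu_\theta$ on $J$ is $\rho_\theta^{\otimes J}$. In particular, $\mu_\theta$ has total mass one.
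\item For $\sigma\in\cS_p$ there is a probability measure $\hat\mu_\sigma$ on $X$ with the same marginals as $\mu_\sigma$ on all sets of size at most $K$.
\end{enumerate}
\end{theorem}

The proof interpolates in the number of repetitions of a pointer, in the manner of the collision lower bound \cite{AS} and of small-range distributions \cite{Zh}. It also truncates a likelihood ratio, as in pseudo-calibration \cite{BHKKMP}.

\begin{proof}
Put $q_0=100K^2a$, and let $t$ be the largest multiple of $K!\,q_0$ not exceeding $n$. As $K!\,q_0\le n^{1/100}a^3$, we have $t\ge n/2$. Regard $[t]$ as a subset of $F$. Let $\Gamma$ be the set of monic polynomials of degree $2K$ over $F$. The values of a uniform $\gamma\in\Gamma$ are $2K$-wise independent and uniform, and no $\gamma\in\Gamma$ takes a value more than $2K$ times.

The set $X$ consists of two kinds of sequences. The first kind is
\begin{equation}\label{first}
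x_i=\omega_{\varphi(i)}\quad(i\in[t]),\qquad\text{where }\omega_l=(\gamma(l),\tau(l))\quad(l\in[q]).
\end{equation}
Here $q=jq_0$ with $j\in[K]$, $\gamma\in\Gamma$, $\tau\in\cS_{2K}$, and $\varphi:[t]\to[q]$ has fibers of equal size. The second kind is
\begin{equation}\label{second}
x_i=\big(\gamma(i),\sigma(\gamma(i))\big)\quad(i\in[t]),\qquad\text{where }\gamma\in\Gamma,\ \sigma\in\cS_p.
\end{equation}
These data can be checked in time polynomial in $n$, which proves (1).

For (2), consider $q$ pointers in which no first coordinate occurs more than $2K$ times. By Hoeffding's inequality, their agreement with a uniform $\theta$ exceeds $3/4$ with probability at most $\exp(-q/(16K))$. The agreement of \eqref{first} equals that of $\omega$, whatever $\varphi$ is. So the probability that some $x\in X$ has agreement greater than $3/4$ is at most
$$
Kn^{4K}\exp(-6Ka)+n^{2K+p}\exp\big(-n/(32K)\big),
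$$
which tends to zero.

We now define the measures. Fix $j\in[K]$ and $q=jq_0$, and choose $\gamma$, $\tau$ and $\varphi$ in \eqref{first} independently and uniformly. The pointers $\omega_l=(z_l,\zeta_l)$ are then $2K$-wise independent and uniform. Let $\nu_j$ be the law of $x$, and set
$$
\Delta_\theta=\sum_{T\subseteq[q],\ |T|\le K}\ \prod_{l\in T}\zeta_l\,\theta(z_l),\qquad
\mu_{\theta,j}(x')=\EE\big[\Delta_\theta\mathbf 1_{x=x'}\big].
$$
This is a polynomial in $\theta$ of degree at most $K$, and $|\mu_{\theta,j}|\le(Kq_0+1)^K\nu_j$.

Let $g$ be a function of $(\omega_l)_{l\in I}$, where $|I|\le K$. The terms of $\Delta_\theta$ with $T\not\subseteq I$ are orthogonal to $g$ by $2K$-wise independence. Hence
$$
\EE[\Delta_\theta g]=\EE\Big[g\prod_{l\in I}\big(1+\zeta_l\theta(z_l)\big)\Big]=\int g\,d\rho_\theta^{\otimes I}.
$$
Now let $J\subseteq[t]$ with $1\le|J|\le K$. For a partition $\cP$ of $J$, let $\rho_\theta^\cP$ be the law of a sequence which is constant on each class, with independent values of law $\rho_\theta$ on different classes. Conditioning on $\varphi$, we find that the marginal of $\mu_{\theta,j}$ on $J$ is
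$$
\sum_\cP w_\cP(s_j)\,\rho_\theta^\cP,\qquad s_j=\frac t{jq_0},
$$
where $w_\cP(s_j)$ is the probability that the fibers of $\varphi$ induce $\cP$. Explicitly,
$$
w_\cP(s)=\frac{\prod_{l=0}^{|\cP|-1}(t-ls)\ \prod_{A\in\cP}\prod_{l=1}^{|A|-1}(s-l)}{t(t-1)\cdots(t-|J|+1)}.
$$
This is a polynomial in $s$ of degree at most $|J|-1\le K-1$. At $s=1$ it equals one for the partition into singletons, and zero for all other partitions.

We therefore extrapolate to $s=1$. Put
$$
c_j=\prod_{i\in[K],\ i\ne j}\frac{1-s_i}{s_j-s_i},\qquad\mu_\theta=\sum_{j=1}^Kc_j\mu_{\theta,j},\qquad\nu=\frac1K\sum_{j=1}^K\nu_j.
$$
Lagrange's formula gives (4). Since $s_i\ge1$, each factor of $c_j$ has absolute value at most $s_i/|s_j-s_i|=j/|i-j|\le K$. Thus
$$
|\mu_\theta|\le\big(K(Kq_0+1)\big)^K\nu\le(101K^4a)^K\nu\le B\nu,
$$
which is (3). Finally, for (5), let $\hat\mu_\sigma$ be the law of \eqref{second} for uniform $\gamma$.
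\end{proof}

\section{Private proofs}\label{sprivate}

A lift could simply treat the two kinds of sequences in $X$ separately. We prevent this by encoding each $x\in X$, together with a proof of membership, so that a few symbols reveal nothing beyond a few pointers.

What we need is a form of zero-knowledge probabilistically checkable proof of proximity \cite{KPT,IW,GOS}, and we claim no novelty for the method. We give a construction, modelled on \cite{IKOS,AHIV}, because we need the encoding to be independent of $\theta$. Two standard theorems are used.

\begin{theorem}[Assignment testers \cite{BGHSV,DR}]\label{tester}
For each $\delta_0>0$ there are constants $q_1$ and $0<\gamma_1\le1$ with the following property. To a Boolean circuit of size $s$ one can associate $s^{O(1)}$ auxiliary bits and $s^{O(1)}$ constraints, each involving at most $q_1$ input or auxiliary bits, such that:
\begin{itemize}
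\item every accepted input has an extension satisfying all the constraints;
\item if an input differs from each accepted input in at least a fraction $\delta_0$ of its bits, then every extension violates at least a fraction $\gamma_1$ of the constraints.
\end{itemize}
\end{theorem}

A two-player game is a \emph{projection game} if, given the questions and the first answer, at most one second answer is accepted.

\begin{theorem}[Parallel repetition \cite{Rao,DS}]\label{repetition}
For each $\gamma_2>0$ there is $\gamma_3>0$ such that, if a projection game has value at most $1-\gamma_2$, then its $r$-fold parallel repetition has value at most $2^{-\gamma_3r}$ for all $r\ge1$. The constant $\gamma_3$ does not depend on the size of the game or of its alphabets.
\end{theorem}

\begin{theorem}\label{private}
There is an absolute constant $\kappa\ge1$ such that the following holds for all large $a$, with $X$ as in Theorem~\ref{measures}. Let $0<\epsilon\le1/2$, $R=\lceil\kappa\log(1/\epsilon)\rceil$ and $m=n^R$. There are random vectors $Y(x)\in[m]^m$ for $x\in X$, sets $J_1,\ldots,J_m\subseteq[t]$ of size at most $R$, and instances $f_\theta$ of Max 2-CSP with $m$ variables for $\theta\in\{\pm1\}^F$, such that:
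\begin{enumerate}
\item If $T\subseteq[m]$ and $|T|\le K/R$, then the law of $Y(x)_T$ depends only on the pointers $x_l$ with $l\in\bigcup_{i\in T}J_i$.
\item Consider a constraint of $f_\theta$ on the variables $i$ and $j$. If $x_l$ agrees with $\theta$ for all $l\in J_i\cup J_j$, then $Y(x)$ always satisfies it.
\item If every $x\in X$ has agreement at most $3/4$ with $\theta$, then $\val(f_\theta)\le\epsilon$.
\end{enumerate}
\end{theorem}

\begin{proof}
\emph{Step 1: blocks.} Let $\FF$ be a finite field of characteristic two with at least $2n$ elements, and identify $\Omega$ with an $\FF_2$-subspace of $\FF$. Introduce one variable for each pointer and one for each wire of the circuit for $X$. This gives polynomials $g_1,\ldots,g_M$ of degree at most two in $M=n^{O(1)}$ variables, such that $X$ is the projection to the first $t$ coordinates of
$$
\{\alpha\in\FF^M:g_1(\alpha)=\cdots=g_M(\alpha)=0\}.
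$$
The number $M$ does not depend on $\FF$, and $2^{4K}\le n$. So we may assume
$$
2^{4K+1}(M+K)\le|\FF|\le n^{O(1)}.
$$
Fix $H\subset\FF\setminus\{0\}$ of size $4K$. Let $\cR$ be the space of polynomials over $\FF$ of degree at most $K$, and $\cR'$ the space of those of degree at most $2K$ that vanish at $0$.

Given $x\in X$, fix a solution $\alpha$ extending it. Choose, independently and uniformly, $Z_i\in\cR$ with $Z_i(0)=\alpha_i$ for $i\in[M]$, and $W_i\in\cR$, $W_i'\in\cR'$ for $0\le i<K$. Note that $g_i(Z)=g_i(Z_1,\ldots,Z_M)$ belongs to $\cR'$. The \emph{blocks} are the following.
\begin{itemize}
\item For $\xi\in H$, the \emph{column} $C_\xi$, which lists the values of all $Z_i$, $W_i$, $W_i'$ at $\xi$.
\item For $b\in\FF$, the two polynomials
\begin{align*}
A_b&=\sum_{i=0}^{K-1}b^iW_i+\sum_{i=1}^Mb^{K+i-1}Z_i\in\cR,\\
A_b'&=\sum_{i=0}^{K-1}b^iW_i'+\sum_{i=1}^Mb^{K+i-1}g_i(Z)\in\cR'.
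\end{align*}
\item For $l\in[t]$, the polynomial $P_l=Z_l\in\cR$ and the pointer $x_l\in\Omega$.
\end{itemize}
There are five families of tests, indexed by the parameters that occur in them.
\begin{enumerate}
\item[(T1)] $A_b(\xi)$ equals the value computed from $C_\xi$.
\item[(T2)] $A_b'(\xi)$ equals the value computed from $C_\xi$.
\item[(T3)] $P_l(\xi)$ equals the entry of $C_\xi$ that stands for $Z_l(\xi)$.
\item[(T4)] $P_l(0)=x_l$.
\item[(T5)] $x_l$ agrees with $\theta$.
\end{enumerate}
The blocks constructed from $x$ pass (T1)--(T4), and only (T5) involves $\theta$.

\emph{Step 2: privacy.} Take at most $K$ blocks. Let $\Xi$ index the columns among them, and let $J$ be the set of $l$ for which $P_l$ or $x_l$ is among them. We claim that their joint law depends only on $x_J$.

For $i\notin J$, the values $Z_i(\xi)$, $\xi\in\Xi$, are independent and uniform, since $|\Xi|\le K$ and $0\notin\Xi$. So the joint law of $(Z_l)_{l\in J}$ and $(C_\xi)_{\xi\in\Xi}$ depends only on $x_J$. Now condition on all the $Z_i$ and on these columns. The $W_i$ are then independent and uniform on cosets of the space $\cR_\Xi$ of members of $\cR$ that vanish on $\Xi$. For any $j\le K$ distinct values of $b$, the map $(W_i)_i\mapsto(\sum_ib^iW_i)_b$ sends $\cR_\Xi^K$ onto $\cR_\Xi^j$, by Vandermonde's determinant. Hence the chosen $A_b$ are independent, and each is uniform among the members of $\cR$ having the values on $\Xi$ prescribed by the columns. The same holds, independently, for the chosen $A_b'$ in $\cR'$. This conditional law depends on the columns only, which proves the claim.

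\emph{Step 3: soundness.} Suppose arbitrary blocks, each in its proper domain, fail less than $1/20$ of the tests in each family. We show that some element of $X$ has agreement greater than $3/4$ with $\theta$.

For at least half of all $b\in\FF$, the set of $\xi$ at which (T1) fails has fewer than $K$ elements. As $H$ has $2^{4K}$ subsets, some $M+K$ of these $b$ have the same such set $E$. Invert the Vandermonde matrix of these values of $b$. We obtain polynomials $Z_1,\ldots,Z_M\in\cR$ that match the corresponding entries of $C_\xi$ for all $\xi\in H\setminus E$. The same argument for (T2) gives a set $E'$ of fewer than $K$ points such that each $g_i(Z)$ coincides on $H\setminus(E\cup E')$ with a member of $\cR'$. That is more than $2K$ points, so $g_i(Z)\in\cR'$. Evaluating at $0$ shows that
$$
\hat x=(Z_1(0),\ldots,Z_t(0))\in X.
$$
If $P_l\ne Z_l$, then these polynomials coincide at no more than $K$ points, so (T3) fails for more than half of all $\xi$. This happens for less than $1/10$ of the indices $l$. By (T4) and (T5), the agreement of $\hat x$ with $\theta$ is greater than $1-1/10-2/20>3/4$.

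\emph{Step 4: small alphabet.} Encode all blocks with one binary code of length $n^{O(1)}$ and constant relative distance $4\delta_0$, which can be encoded and recognized in polynomial time. Each test in (T1)--(T4) concerns two blocks. Apply Theorem~\ref{tester} to the circuit that accepts the encodings of the pairs which pass the test.

The new variables are the pointers $x_l$, the bits encoding the other blocks, and the auxiliary bits. A bit of the encoding of $x_l$ is read off from the variable $x_l$. The tests (T5) are kept unchanged. A random constraint is obtained by choosing a family, then a test, and then a constraint of that test, all uniformly. There are $n^{O(1)}$ variables and constraints. In the intended assignment, with auxiliary bits chosen by a fixed rule, each variable is a function of at most two blocks and does not depend on $\theta$.

Given any assignment, decode each string to a nearest encoded block. If the two decoded blocks fail their test, then the pair of strings is at relative distance at least $\delta_0$ from every accepted pair. Under the hypothesis of (3), Step 3 therefore shows that every assignment violates a random constraint with probability at least $\gamma_1/100$.

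\emph{Step 5: repetition.} Consider the game in which the first player receives the name of a random constraint and answers with values of its variables. The second player receives one of these variables at random and answers with a value. They win if the constraint is satisfied and the answers are consistent. This is a projection game, and under the hypothesis of (3) its value is at most $1-\gamma_1/(100q_1)$. By Theorem~\ref{repetition}, its $r$-fold repetition has value at most $\epsilon$ for some $r=O(\log(1/\epsilon))$.

Let $f_\theta$ be the instance whose variables are the questions of the repeated game, and whose constraints are the winning conditions. Let $Y(x)$ consist of the answers given by the intended assignment. There are $n^{O(r)}$ questions and answers, and each coordinate of $Y(x)$ is a function of at most $2q_1r$ blocks. Choose $\kappa$ so large that these numbers are at most $m$ and $R$, respectively, and pad with constant variables and with symbols that satisfy no constraint. Let $J_i$ be the set of $l$ such that $P_l$ or $x_l$ is one of the blocks used by coordinate $i$. Then (1) follows from Step 2, (2) from Step 1, and (3) has just been proved.
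\end{proof}

\section{Proof of the main theorem}\label{sproof}

\begin{proof}[Proof of Theorem~\ref{main}]
Put
$$
R=\lceil\kappa\log(1/\epsilon)\rceil,\qquad a=\left\lfloor\frac{\log N}{5R}\right\rfloor,\qquad m=n^R,\qquad k=\lfloor K/R\rfloor,
$$
with $n$, $K$, $B$ and $p$ as in \eqref{param}. Then $m^5\le N$. All estimates below hold for large $N$, uniformly in $\epsilon$. The range of $\epsilon$ gives $R\le2\kappa\sqrt{\log N}/\log\log N$, so that
$$
a\ge\frac{\log N}{10R}\ge\frac{\sqrt{\log N}\,\log\log N}{20\kappa},\qquad
\frac KR\ge\frac{\log N}{2000R^2\log\log N}\ge\frac{\log\log N}{8000\kappa^2}.
$$
In particular $a$ is large, $k\ge2$, and $1/\epsilon=n^{o(1)}$. Let $d=m^{k/2}$. Then $d\,m^{-k}\le1/n$, and
$$
a^2\ge\log d\ge\frac{Ka}4\ge\frac{\log^2N}{80000R^2\log\log N}.
$$
So $d\ge d(N,\epsilon)$ for a suitable absolute constant $c$. We may therefore assume that $Q=\pi(\Lambda_+\cap L)$ for a hyperbolic polynomial $h$ of degree at most $d$.

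Identify $[m]\times[m^4]$ with a set of variables in $[N]$, and give the remaining variables the value $1$. For each assignment $Y$ of values in $[m]$ to the identified variables, choose $\bb(Y)\in\Lambda_+\cap L$ with $\pi(\bb(Y))=\chi(Y)$. Let $\mathcal B$ be the set of these vectors. Replace $h$ by the polynomial in Lemma~\ref{center}. This only shrinks $\Lambda_+$, and it provides $\ww\in\Lambda_{++}\cap\conv\mathcal B$ with $\tr_\ww\le d$ on $\mathcal B$. Choose $\iota$ as in Lemma~\ref{hide}.

Take $X$, $\nu$ and $\mu_\theta$ from Theorem~\ref{measures}, and $Y(x)$ and $f_\theta$ from Theorem~\ref{private}. Regard $f_\theta$ as an instance with $N$ variables by placing its $i$th variable at $(i,\iota(i))$. Values outside $[m]$ satisfy no constraint, so the optimum is unchanged. Define
$$
\vv(x)=\EE\,\bb_\iota(Y(x)),\qquad
\uu(\theta)=\sum_{x\in X}\mu_\theta(x)\vv(x),\qquad
\ee=\frac12\ww+\frac12\sum_{x\in X}\nu(x)\vv(x).
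$$
The vectors $\vv(x)$ and $\ee$ lie in $\conv\mathcal B$. Also $\ww\preceq2\ee$, so $\ee\in\Lambda_{++}$, and we use $\ee$ as the direction of hyperbolicity. By Theorem~\ref{measures}~(3), $\uu$ is a polynomial map of degree at most $K$, and
\begin{equation}\label{upper}
\uu(\theta)\preceq B\sum_x\nu(x)\vv(x)\preceq2B\ee\qquad\text{for all }\theta.
\end{equation}

By Lemma~\ref{hide} and Theorem~\ref{private}~(1), the map $\vv$ on $X$ is a sum of $K$-juntas and a remainder $\rr$ with $\|\rr(x)\|_\ww\le1/n$. For $\sigma\in\cS_p$, the measures $\mu_\sigma$ and $\hat\mu_\sigma$ give each $K$-junta the same integral. Hence
$$
\uu(\sigma)=\sum_x\hat\mu_\sigma(x)\vv(x)+\sum_x\big(\mu_\sigma(x)-\hat\mu_\sigma(x)\big)\rr(x).
$$
The first sum lies in $\Lambda_+$, and the second has seminorm $\|\cdot\|_\ww$ at most $(B+1)/n$. Consequently
\begin{equation}\label{lower}
\uu(\sigma)\succeq-\frac{B+1}n\,\ww\succeq-\frac{4B}n\,\ee\qquad\text{for all }\sigma\in\cS_p.
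\end{equation}

By \eqref{upper} and \eqref{lower} we may apply Theorem~\ref{signing} with $2B$ in place of $B$, with $\eta=4B/n$, and with $\delta=\epsilon$. Indeed
$$
\ell=\lceil(2B/\epsilon)\ln(8d)\rceil\le n^{1/10},
$$
so $2\ell K\le p$ and $4\ell\eta\le2B$. Thus $\uu(\theta)+\epsilon\ee\in\Lambda_+$ for at least three quarters of all $\theta$. By Theorem~\ref{measures}~(2) and Theorem~\ref{private}~(3), at least half of all $\theta$ have $\val(f_\theta)\le\epsilon$. Fix a $\theta$ with both properties. Since $\mu_\theta$ has total mass one,
$$
\uu^*=\frac{\uu(\theta)+\epsilon\ee}{1+\epsilon}
$$
is an affine combination of points of $\mathcal B$. So $\uu^*\in\Lambda_+\cap L$, and $\pi(\uu^*)\in Q$.

It remains to evaluate $f_\theta$ at this point. For a constraint on the variables $i$ and $j$, let $g(x)$ be the probability that $Y(x)$ satisfies it. As $k\ge2$, Theorem~\ref{private}~(1) shows that $g(x)$ depends only on $x_J$, where $J=J_i\cup J_j$ has size at most $K$. The marginal of $\mu_\theta$ on $J$ is $\rho_\theta^{\otimes J}$. Every point of its support is therefore the restriction of some $x\in X$, and consists of pointers that agree with $\theta$. By Theorem~\ref{private}~(2), $g=1$ at all these points, so $\sum_x\mu_\theta(x)g(x)=1$. The average of $g(x)$ over the constraints is $f_\theta(\pi(\vv(x)))$, and we conclude that $f_\theta(\pi(\uu(\theta)))=1$. Finally $f_\theta(\pi(\ee))\ge0$, since $\pi(\ee)\in\CSP_N$. Hence
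$$
f_\theta(\pi(\uu^*))\ge\frac1{1+\epsilon}\ge1-\epsilon.\qedhere
$$
\end{proof}

\section{Stable sets and norms}\label{sspec}

\begin{proof}[Proof of Theorem~\ref{specifics}]
The stable sets of $G_N$ are exactly the subsets of the supports of the vectors $\chi(y)$. Hence $\CSP_N\subseteq\STAB(G_N)\subseteq U_N$. An instance $f$ has nonnegative coefficients, so its maximum over each of these three sets is $\val(f)$.

Suppose $\CSP_N\subseteq Q\subseteq C\cdot U_N$, and $Q$ has a hyperbolic lift of degree at most $D$. Theorem~\ref{main}, with $\epsilon=1/(3C)$, gives an instance $f$ such that
$$
\frac23\le1-\epsilon\le\sup_Qf\le C\val(f)\le\frac13,
$$
a contradiction. This proves (1). For (2), note that $\|\vv\|_\ee\le1$ if and only if $(\ee-\vv,\ee+\vv)\in\Lambda_+\times\Lambda_+$. This product is the cone of a hyperbolic polynomial of degree $2\deg h\le D$, so the same argument applies.
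\end{proof}

\begin{remark}
The exponent in Theorem~\ref{main} is limited by the requirement that $B=(\log n)^{5K}$ be smaller than $p$. We do not know whether constant-factor approximation requires degree $\exp(N^{\Omega(1)})$. The proof also needs a large alphabet, since a single variable must be able to point to any coordinate of $\theta$. It does not decide whether hyperbolic programs of polynomial degree can beat the ratio $7/8$ for Max-3SAT.
\end{remark}

\end{document}
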